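\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\h}{\mathfrak h}\newcommand{\F}{\mathfrak F}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}\newcommand{\cV}{\mathcal V}
\newcommand{\1}{\mathbf 1}\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\Gc}{\check\Gamma}\newcommand{\tK}{\widetilde K}
\newcommand{\tH}{\widetilde H}\newcommand{\bH}{\overline H}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Compton scattering at arbitrary coupling]{Asymptotic completeness of Compton scattering in non-relativistic QED at arbitrary coupling}
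\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Compton scattering at a spinless electron in non-relativistic QED, with an ultraviolet cutoff and without infrared regularization. For every value of the finestructure constant and of the cutoff, we prove asymptotic completeness in an energy interval above the bottom of the spectrum. As $t\to\pm\infty$, every state in this interval is described by an electron on its mass shell and by free photons in the coherent representation belonging to the electron's velocity. In particular, the scattering matrix is unitary. The key estimate shows that the energy not yet radiated at time $t$ decays almost like $1/t$. No expansion in the coupling constant is used.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we consider the scattering of light by a free, spinless electron in non-relativistic Quantum Electrodynamics (QED). The Hamiltonian $H$ is translation invariant and has a fixed ultraviolet cutoff. No infrared regularization is imposed. We write $E(p)$ for the lowest energy at total momentum $p$.

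According to Bloch and Nordsieck \cite{BN}, an electron that leaves a collision with velocity $u\neq0$ is accompanied by infinitely many photons, whose amplitude near $k=0$ depends only on $u$. For small values of the finestructure constant $\alpha$, Chen and Fr\"ohlich \cite{CF} showed that the dressed electron of momentum $p$ determines the corresponding coherent representation, with $u=\nabla E(p)$. They had Compton scattering in view, where two questions arise. Is there a scattering state for each configuration of one electron and such radiation? And is every state a scattering state? The second property is \emph{asymptotic completeness}.

We answer both questions affirmatively, for \emph{every} $\alpha>0$ and every ultraviolet cutoff, at all energies below a threshold $\Sigma>\inf\operatorname{spec}H$.

Infraparticle scattering states were constructed at small coupling by Pizzo \cite{Pi2} for Nelson's model, following proposals in \cite{Fr}, and by Chen, Fr\"ohlich and Pizzo \cite{CFP1,CFP2} for non-relativistic QED; see also \cite{BDG}. These papers do not address completeness. Fr\"ohlich, Griesemer and Schlein \cite{FGS2} proved completeness of Compton scattering for scalar bosons, at small coupling and with an infrared cutoff. For massless bosons without such a cutoff, completeness is known for the weakly coupled spin-boson model, and for bound electrons under an assumption on the photon number \cite{DGK,FS}. In these systems the asymptotic fields are in the Fock representation. At arbitrary coupling, Hasler and Siebert \cite{HS} constructed the dressed electron states for almost all $|p|<1$. We know of no earlier construction of Compton scattering states in this model beyond small coupling.

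Our result has two limitations. The electron is spinless, because we use the diamagnetic inequality. The threshold $\Sigma$ depends on $\alpha$ and on the cutoff, and it comes from a compactness argument. We do not reach the natural bound $\inf\operatorname{spec}H+mc^2/2$.

\section{Definition of the model}

We set $\hbar=c=m=1$, $\om=|k|$ and $\hat k=k/\om$. Let $\F$ be the Fock space over
\[\h=\{f\in L^2(\R^3;\C^3):k\cdot f(k)=0\},\]
with vacuum $\Omega_f$, and let $H_f=d\Gamma(\om)$, $P_f=d\Gamma(k)$. The Hilbert space is $\cH=L^2(\R^3)\otimes\F$. The annihilation operator $a(k)$ is a transverse vector. We regard $a\psi=(a(k)\psi)_k$ as an element of $\h\otimes\cH$, so that $\|Xa\psi\|^2=\la\psi,d\Gamma(X^*X)\psi\ra$ for a one-photon operator $X$.

Fix $\alpha>0$ and a real, even function $\kappa\in C_c^\infty(\R)$ with $\kappa(0)=1$. We define
\begin{gather*}
G(k)=\sqrt\alpha\,\kappa(\om)\,\om^{-1/2}(1-\hat k\otimes\hat k),\qquad
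A(x)=\int dk\,G(k)\big(e^{ikx}a(k)+e^{-ikx}a^*(k)\big),\\
v=-i\nabla_x-A(x),\qquad H=\tfrac12v^2+H_f .
\end{gather*}
The total momentum $P=-i\nabla_x+P_f$ commutes with $H$. In its spectral representation $\cH=L^2(\R^3_P;\F)$, we have $x=i\nabla_P$ and
\[H(P)=\tfrac12(P-P_f-A(0))^2+H_f,\qquad v=\nabla_PH(P).\]
The annihilation operators on the fibers are $b(k)=e^{ikx}a(k)$. They obey the pull-through formula
\begin{equation}\label{pull}
b(k)H(P)=(H(P-k)+\om)\,b(k)-G(k)v .
\end{equation}
We put
\[E(P)=\inf\operatorname{spec}H(P),\qquad K=H-E(P).\]
The function $E(P)-P^2/2$ is concave and even, so $E(P)\le E(0)+P^2/2$.

The following facts are proved in \cite{Hi2}. For the positivity of the integrand, see also \cite{Hi1} and \cite[Section 10]{Ma}.

\begin{theorem}\label{known}
Let $\kappa$ be any bounded real function of compact support. Then $H$ is self-adjoint on $D(-\Delta+H_f)$, and $H(P)$ on $D(P_f^2+H_f)$. One can realize $\F$ as $L^2$ of a probability space, with $\Omega_f=1$, in such a way that
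\[e^{-tH(P)}=\mathbb E\big[e^{iP\cdot\mathsf B_t}\,\mathsf T_t\big].\]
Here $\mathsf B$ is a Brownian motion, and $\mathsf T_t$ is a positivity improving contraction that depends on $\mathsf B$ but not on $P$. Moreover, $\la\Omega_f,\mathsf T_t\Omega_f\ra=\exp(-\int\kappa(\om)^2q_t(k,\mathsf B)\,dk)$, with $q_t\ge0$ independent of $\kappa$.
\end{theorem}

It follows that $H(0)$ has at most one ground state, and that $E(0)$ is the exponential decay rate of $\la\Omega_f,e^{-tH(0)}\Omega_f\ra$. Displaying the dependence on $\kappa$, we obtain
\begin{equation}\label{dia}
E_\kappa(0)\le E_{\kappa'}(0)\le E_{\kappa'}(P)\qquad\text{if }|\kappa|\le|\kappa'| .
\end{equation}
Since $H(P+q)=H(P)+q\cdot v+q^2/2\ge E(0)$, we have, for unit vectors $e$ and all $\mu>0$,
\begin{equation}\label{vel}
\pm e\cdot v\le\mu^{-1/2}(\bH+\mu),\qquad \bH:=H(P)-E(0).
\end{equation}

We write $\la X\ra_w=\la w,Xw\ra$ and $w_t=e^{-itH}w$. Constants, including those hidden in $\lesssim$, may depend on $\alpha$ and $\kappa$.

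\section{Statement of the main theorems}

Let $\cH_\Sigma=\operatorname{Ran}\1(H<\Sigma)$. For $|u|<1$, let
\[f_u(k)=\frac{G(k)u}{\om-u\cdot k}.\]
Up to a sign, this is the amplitude found in \cite{CF}. It is square integrable only if $u=0$.

\subsection{The number of emitted photons}

\begin{theorem}\label{main1}
For every $\alpha>0$ and every $\kappa$, there is $\Sigma>E(0)=\inf\operatorname{spec}H$ such that the following holds on $\cH_\Sigma$.
\begin{enumerate}
\item[1.] If $(1+\om^{-1/2})h\in\h$, the strong limits
\[a^\sharp_\pm(h)=\lim_{t\to\pm\infty}e^{itH}a^\sharp(e^{-it\om}h)e^{-itH}\]
exist.
\item[2.] There are triples $u_\pm$ of commuting self-adjoint operators, with $|u_\pm|<1$, such that $e^{itH}F(x/t)e^{-itH}\to F(u_\pm)$ strongly as $t\to\pm\infty$, for all $F\in C_0(\R^3)$.
\item[3.] For all $\psi$ in a dense subspace $\cD\subset\cH_\Sigma$,
\begin{equation}\label{number}
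\int dk\,\big\|\big(a_\pm(k)+f_{u_\pm}(k)\big)\psi\big\|^2<\infty .
\end{equation}
\end{enumerate}
\end{theorem}

Thus the expected number of outgoing photons of energy above $\sigma$ grows like $\log(1/\sigma)$ for $\psi\in\cD$, unless $u_+\psi=0$. Also, $(a_+-a_-)\psi$ equals $(f_{u_-}-f_{u_+})\psi$ up to a square integrable function of $k$. This is the leading soft photon theorem.

\subsection{Asymptotic completeness}

Let $\cB=\{p:E(p)<\Sigma\}$. We will see that $E$ is $C^1$ on $\cB$, with $|\nabla E|<1$, and that $E(p)>E(0)$ for $p\ne0$. On $\cH^{as}=L^2(\cB,dp)\otimes\F$, we define
\begin{gather*}
c(k)=a(k)-f_{\nabla E(p)}(k),\\
H^{as}=E(p)+\int dk\,\om\,c^*(k)c(k),\qquad P^{as}=p+\int dk\,k\,c^*(k)c(k).
\end{gather*}
These operators are self-adjoint in the usual way, because $\om^{1/2}f_u$ and $\om f_u$ belong to $\h$. They describe a free electron and free photons in the coherent representation labeled by $\nabla E(p)$.

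\begin{theorem}\label{main2}
For every $\alpha>0$ and every $\kappa$, the threshold $\Sigma$ in Theorem \ref{main1} can be chosen so that there are unitary operators
\[\Omega_\pm:\operatorname{Ran}\1(H^{as}<\Sigma)\longrightarrow\cH_\Sigma\]
with
\begin{align*}
H\Omega_\pm&=\Omega_\pm H^{as},& P\,\Omega_\pm&=\Omega_\pm P^{as},\\
a_\pm(h)\Omega_\pm&=\Omega_\pm c(h),& u_\pm\Omega_\pm&=\Omega_\pm\nabla E(p).
\end{align*}
In particular, the scattering matrix $\Omega_+^*\Omega_-$ is unitary.
\end{theorem}

\section{Infraparticle scattering}

In \cite{Pi2,CFP1}, scattering states are limits of explicit vectors that contain a dressing transformation and a Dollard phase. We identify them instead by their asymptotic observables, in the spirit of Fr\"ohlich, Morchio and Strocchi \cite{FMS}. This leaves a $p$-dependent phase in $\Omega_\pm$ free, as does the choice of the Dollard phase. The proof has three steps.

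\emph{Step 1: The mass shell} (Section \ref{shell}). The small parameter is the velocity of the electron. Indeed, \eqref{dia} implies that soft photons couple weakly to a slow electron, whatever the value of $\alpha$. This allows us to descend through the infrared scales as in Pizzo's method \cite{Pi1}. The first scale is supplied by the uniqueness of the ground state of $H(0)$, through a compactness argument of the type used in \cite{GLL,HS}.

\emph{Step 2: Decay of the unradiated energy} (Sections \ref{out} and \ref{key}). We move the photons emitted before time $T$ into an auxiliary Fock space, with the factorization map of \cite{DG,FGS2}. A virial estimate shows that almost all of the remaining excess energy has left by time $2T$. It is a time-dependent relative of the low-energy Mourre estimates of \cite{FGSi,CFFS}. Iteration gives a decay rate close to $1/T$.

\emph{Step 3: The asymptotic representation} (Section \ref{proofs}). At this rate, the electron moves on a straight line for a time much longer than $T$, and the soft field can be computed. This yields the coherent representation, and it shows that the electron momentum has simple Lebesgue spectrum.

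\section{The mass shell}\label{shell}

For $\sigma>0$, let $\F_{>\sigma}$ be the Fock space of photons with $\om>\sigma$. Let $H^\sigma(P)$ be the fiber Hamiltonian with cutoff function $\kappa\1(\om>\sigma)$, acting on $\F_{>\sigma}$. Define $E^\sigma$, $K^\sigma$, $v^\sigma$ accordingly, and let $\sigma=0$ refer to $H(P)$. Inequality \eqref{vel} holds for $H^\sigma$, too.

Given $0\le\sigma<\rho\le1$, let $H_s$, $P_s$, $A_s$ be the field energy, the field momentum and the vector potential of the modes $\sigma<\om\le\rho$. On $\F_{>\sigma}$, we define
\[\tH=H^\rho(P-P_s)+H_s,\qquad \tK=\tH-E^\rho(P).\]
We put $\eta=C(|P|+\rho^{1/2})$, with $C$ sufficiently large.

\begin{lemma}\label{compare}
For all $P$,
\begin{equation}\label{cmp0}
\pm(H^\sigma(P)-\tH)\le C\rho^{1/2}(\tH-E^\rho(0)+\rho).
\end{equation}
If $\eta$ is small, then
\begin{gather}
\pm(K^\sigma-\tK)\le\eta(\tK+\rho),\qquad \tK\ge(1-\eta)H_s,\label{cmp1}\\
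\pm(\tK-K^\rho-H_s)\le\eta(K^\rho+H_s)\quad\text{on }\operatorname{Ran}\1(H_s\le\rho).\label{cmp2}
\end{gather}
\end{lemma}

\begin{proof}
For real $z$, the operator
\[\tH-z\operatorname{Re}\big(A_s\cdot(v^\rho-P_s)\big)+\tfrac12z^2A_s^2\]
is a restriction of the fiber Hamiltonian with cutoff function $\kappa\1(\om>\rho)+z\kappa\1(\sigma<\om\le\rho)$. By \eqref{dia}, it is bounded below by $E^\rho(0)$. For $z=1$ it equals $H^\sigma(P)$. Optimizing over $z$ and using $A_s^2\lesssim\rho(H_s+\rho)$, we find
\begin{equation}\label{cmp3}
|\la H^\sigma(P)-\tH\ra|\lesssim\big(\rho\,\la\tH-E^\rho(0)\ra\la H_s+\rho\ra\big)^{1/2}+\rho\la H_s+\rho\ra .
\end{equation}
Since $H_s\le\tH-E^\rho(0)$, this implies \eqref{cmp0}.

Let $p=|P|+\rho^{1/2}$. For $|k|\le p$, \eqref{vel} with $\mu=p^2$ gives
\[\pm(H^\rho(P-k)-H^\rho(P))\le p^{-1}|k|K^\rho+2p|k| .\]
For $|k|>p$, we have $H^\rho(P-k)-E^\rho(P)\ge-P^2/2\ge-p|k|$. As $|P_s|\le H_s$, we obtain \eqref{cmp2} and the second bound in \eqref{cmp1}. Now insert $H_s\le2\tK$ and $\tH-E^\rho(0)\le\tK+P^2/2$ into \eqref{cmp3}. This gives $\pm(H^\sigma(P)-\tH)\le\frac12\eta(\tK+\rho)$. Hence $|E^\sigma(P)-E^\rho(P)|\le\eta\rho/2$, and \eqref{cmp1} follows.
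\end{proof}

\begin{lemma}\label{compact}
Let $\sigma_n\to0$ and $P_n\to P$. Let $\phi_n\in\F_{>\sigma_n}$ be unit vectors whose spectral support for $H^{\sigma_n}(P_n)-E^{\sigma_n}(0)$ lies in $[e_n,e_n+\sigma_n^3]$, with $0\le e_n\le\sigma_n/2$. Then a subsequence of $\phi_n\otimes\Omega_f$ converges in norm to a vector $\Psi$ with $H(P)\Psi=E(0)\Psi$.
\end{lemma}

\begin{proof}
We drop the index $n$, and write $\bH=H^\sigma(P)-E^\sigma(0)$. For $\om>\sigma$,
\[L(k):=H^\sigma(P-k)-E^\sigma(0)+\om-e\ge\om/2 .\]
By \eqref{pull},
\[b(k)\phi=L(k)^{-1}G(k)v^\sigma\phi+L(k)^{-1}b(k)(\bH-e)\phi .\]
The last term is $O(\sigma^{3/2})$ in $L^2(dk)$. On the support of $G$, \eqref{vel} gives $\bH+\om\lesssim L(k)$. With $\mu=\om$, it also gives $\|(\bH+\om)^{-1/2}v^\sigma\phi\|\lesssim1$. So the first term is $O(1/\om)$. It has bounded support, and it is equicontinuous in $k$ away from $k=0$.

Thus the photon numbers are bounded, and each $m$-photon component is precompact by the Kolmogorov--Riesz criterion. Hence a subsequence converges. The expectation of $H(P_n)$ in $\phi_n\otimes\Omega_f$ is at most $E^{\sigma_n}(0)+\sigma_n\le E(0)+\sigma_n$. Lower semicontinuity completes the proof.
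\end{proof}

\begin{lemma}\label{strict}
$E(P)>E(0)$ for $P\ne0$, and $E(P)\to\infty$ as $|P|\to\infty$.
\end{lemma}

\begin{proof}
In any normalized state, $\la H(P)\ra\ge\frac12|\la v\ra|^2+\la H_f\ra$ and $|\la v\ra-P|\lesssim\la H_f\ra+1$. This gives the second claim.

Suppose that $E(P)=E(0)$. Trial states without photons below $\rho$ give $E(0)\le E^\rho(0)+C\rho^2$. By \eqref{cmp0} with $\sigma=0$, $\inf\operatorname{spec}\tH\le E^\rho(0)+C\rho^{3/2}$. So there are $P_\rho\to P$ with $E^\rho(P_\rho)\le E^\rho(0)+C\rho^{3/2}$. Lemma \ref{compact} yields a normalized ground state $\Psi$ of $H(P)$. By Theorem \ref{known},
\[e^{-tE(0)}=\mathbb E\big[e^{iP\cdot\mathsf B_t}\la\Psi,\mathsf T_t\Psi\ra\big]\le\mathbb E\,\la|\Psi|,\mathsf T_t|\Psi|\ra\le e^{-tE(0)} .\]
Hence $|\Psi|$ is the strictly positive ground state of $H(0)$, and the first inequality is an equality. Since $\mathsf T_t$ improves positivity, $\Psi$ has constant phase. Then $e^{iP\cdot\mathsf B_t}=1$ almost surely, so $P=0$.
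\end{proof}

\begin{lemma}\label{gap}
For $|P|$ and $\rho$ sufficiently small, $K^\rho$ has a unique ground state $\Psi^\rho(P)$, and $K^\rho\ge\rho/4$ on its orthogonal complement.
\end{lemma}

\begin{proof}
At $P=0$, the second min-max value of $K^\rho$ is at least $\rho/2$ for all small $\rho$. Otherwise, Lemma \ref{compact} would apply to two orthogonal sequences and give two orthogonal ground states of $H(0)$. Fix a small $\rho_1$. By continuity, the assertion holds at $\rho=\rho_1$ for small $|P|$.

Suppose that it holds at some $\rho\le\rho_1$, and let $\sigma\in[\rho/16,\rho/4]$. On vectors without photons in $(\sigma,\rho]$, $\tK$ equals $K^\rho$. On their complement, $\tK\ge(1-\eta)\sigma$. By \eqref{cmp1}, the second min-max value of $K^\sigma$ is therefore at least $(1-\eta)^2\sigma-\eta\rho\ge\sigma/4$. Induction covers all $\sigma\le\rho_1/4$.
\end{proof}

Now take $\sigma=0$, and let $\Pi=|\Psi^\rho\ra\la\Psi^\rho|\otimes\1(H_s\le\rho)$. Lemmas \ref{compare} and \ref{gap} give
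\begin{equation}\label{proj}
1-\Pi\le8\tK/\rho\le C(K/\rho+\eta).
\end{equation}
The next lemma says that a small excess energy is carried by soft photons, and that it barely affects the velocity.

\begin{lemma}\label{soft}
Let $|P|$ and $\rho$ be sufficiently small.

(a) If $\lambda\le\rho$ and $w\in\operatorname{Ran}\1(K\le\lambda)$, then
\[|\la K-H_s\ra_w|\lesssim\big(\lambda(\lambda/\rho+\eta)^{1/2}+\eta\rho\big)\|w\|^2 .\]

(b) $E$ is differentiable, $\nabla E$ is H\"older continuous with exponent $\frac12$, and $|\nabla E(P)|\le2|P|$. For unit vectors $\phi$,
\[|\la v\ra_\phi-\nabla E(P)|\lesssim\la K\ra_\phi^{1/3}+\la K\ra_\phi^{1/2}.\]
\end{lemma}

\begin{proof}
(a) Let $\|w\|=1$. By \eqref{cmp1}, $\la H_s\ra\le\la K\ra+C\eta\rho$. Conversely, $\la K\ra\le|\la\Pi w,Kw\ra|+\lambda\|(1-\Pi)w\|$. The polarized forms of \eqref{cmp1} and \eqref{cmp2} give
\[\la\Pi w,Kw\ra=\la H_s\ra_{\Pi w}+O(\eta\rho).\]
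Since $\la H_s\ra_{\Pi w}\le\la H_s\ra_w$, the claim follows from \eqref{proj}.

(b) Fix a unit vector $e$. Let $r(\lambda)$ be the diameter of the set
\[I(\lambda)=\{\la e\cdot v\ra_\phi:\|\phi\|=1,\ \la K\ra_\phi\le\lambda\}.\]
By \eqref{vel}, $r(\lambda)\lesssim(\lambda+P^2)^{1/2}$. Let $M$ be large, $\eta\le1/M$, and $\la K\ra_\phi\le\rho/M$. Put $\phi^\perp=(1-\Pi)\phi$. By \eqref{cmp1}, \eqref{cmp2} and \eqref{proj}, $\|\phi^\perp\|^2\lesssim1/M$, and $\tK$ has expectation $O(\rho/M)$ in both $\Pi\phi$ and $\phi^\perp$.

Therefore the vectors $\Pi\phi$ and $\Pi\phi\pm M^{1/2}\phi^\perp$ have norms comparable to $1$, and $K$ has expectation $O(\rho)$ in each. Let $c$ be the normalized expectation of $e\cdot v$ in $\Pi\phi$. Then $e\cdot v-c$ has expectation $O(r(C\rho))$ in the other two vectors. Taking the sum and the difference gives
\[|\la e\cdot v\ra_\phi-c|\lesssim M^{-1/2}r(C\rho).\]
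Since $v=v^\rho-P_s-A_s$, we have $c=\la e\cdot v^\rho\ra_{\Psi^\rho}+O(\rho)$. Thus
\[r(\rho/M)\le CM^{-1/2}r(C\rho)+C\rho ,\]
with $C$ independent of $M$. For $M$ large, iteration gives $r(\lambda)\lesssim\lambda^{1/3}$ for $\lambda\le1$.

So the sets $I(\lambda)$ shrink to a point $e\cdot u$, and the last assertion holds with $u$ in place of $\nabla E$. Inserting it into $H(P+q)=H(P)+q\cdot v+q^2/2$, we get
\[|E(P+q)-E(P)-q\cdot u|\lesssim|q|^{3/2}\]
for small $q$, uniformly in $P$. Hence $u=\nabla E(P)$, and $\nabla E$ is H\"older continuous. Finally, \eqref{vel} with $\mu=P^2$ gives $|u|\le2|P|$.
\end{proof}

\section{The outgoing radiation}\label{out}

We treat $t\to+\infty$. For $t\to-\infty$, reverse the signs of $t$ and of the variable $s$ introduced below. Let
\[\Sigma=E(0)+\e,\qquad \cK_j=\operatorname{Ran}\1(H<E(0)+j\e),\qquad \delta=10^{-3},\qquad\sigma_T=T^{-1+\delta}.\]
By Lemma \ref{strict}, $|P|\le p_\e$ on $\cK_6$, where $p_\e\to0$ as $\e\to0$. We take $\e$ so small that Section \ref{shell} applies. Outside the ball $|P|\le p_\e$, the symbol $\nabla E$ denotes a H\"older continuous extension bounded by $Cp_\e$.

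From now on, constants may depend on $\e$, unless they multiply $\eta$, $p_\e$ or the parameter $\theta$ of Section \ref{key}. Vectors may carry auxiliary tensor factors. A quantity is \emph{negligible} if it is $O(T^{-n})$ for all $n$, where $T$ is the time scale under consideration.

We often use the following elementary fact. If the spectra of self-adjoint operators $X_1$, $X_2$ lie in half-lines at distance $d$, then
\begin{equation}\label{syl}
\|Y\|\le d^{-1}\|X_1Y-YX_2\| .
\end{equation}

\subsection{Propagation estimates}

\begin{lemma}\label{cone}
Let $\chi\in C_c^\infty(-\infty,E(0)+6\e)$, and let $Q$ be one of $1$, $v$, $H_f+1$, $(H_f+1)^{1/2}v$. If $\e$ is small, then for $r\ge1$ and all $n$,
\[\big\|\1\big(|x|\ge2r+10^{-3}|t|\big)\,Qe^{-itH}\chi(H)\,\1(|x|\le r)\big\|\le C_n(r+|t|)^{-n}.\]
\end{lemma}

\begin{proof}
By the Helffer--Sj\"ostrand formula, $P\mapsto Q\chi(H(P))$ is smooth and has compact support. So its kernel in $x$ decays rapidly. It therefore suffices to study $e^{-itg}$, where $g(P)=\e g_1(\bH/\e)$, $g_1\in C_c^\infty$, and $g_1(y)=y$ on $[0,6]$. The same formula and \eqref{vel}, with $\mu=\e$, give $\|\nabla_Pg\|\le C_0\sqrt\e$, where $C_0$ is an absolute constant.

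Put $d=r+|t|$. Convolve $g$ with a mollifier whose Fourier transform is supported in $|y|\le d^{1/2}$ and equals $1$ on $|y|\le d^{1/2}/2$. The result $g_d$ differs from $g$ by $O(d^{-n})$. It is entire of exponential type $d^{1/2}$. By Bernstein's inequality, $\|\operatorname{Im}g_d(P+iq)\|\le C_1\sqrt\e\,|q|$ for $|q|=d^{-1/2}$, with $C_1$ absolute. Hence
\[\|e^{q\cdot x}e^{-itg_d}e^{-q\cdot x}\|\le e^{C_1\sqrt\e|q||t|}.\]
Taking $q$ along the six coordinate directions proves the claim.
\end{proof}

We call $w$ \emph{confined at time $t$} if $\|\1(|x|\ge t/100)w_t\|=O(t^{-n})$ for all $n$. If also $w\in\cK_5$, then $w_t$ differs negligibly from $\chi(H)\1(|x|\le t/100)w_t$ for a suitable $\chi$, and Lemma \ref{cone} applies to this vector.

To localize photons, identify $f\in\h$ with $\om f(\om\hat k)$. This embeds $\h$ into $L^2(\R,d\om;L^2(S^2;\C^3))$, where we define $s=i\partial_\om$. The free evolution $e^{-it\om}$ shifts $s$ by $t$, and $e^{-ikx}$ shifts it by $\hat k\cdot x$.

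A \emph{$T$-cutoff} is a function $\zeta(\om)$ supported in $\om\ge c\sigma_T$, with $|\zeta^{(n)}|\le C_n\om^{-n}$ for all $n\ge0$. By \eqref{syl}, the operators $\zeta$ and $\om^{\pm1/2}\zeta$ are negligible between half-lines in $s$ at distance $cT$. Also, $\zeta e^{-ikx}G$ is $O((\sigma_Td)^{-n})$ at distance $d$ from $s=\hat k\cdot x$. A negligible vector $z$ stays negligible under $Xa$ if $\|d\Gamma(X^*X)z\|$ is polynomially bounded. This will always be the case below, because $H_f\le H$.

By \eqref{pull},
\begin{equation}\label{duh}
aw_t=e^{-it(H+\om)}aw+i\int_0^te^{-i(t-r)(H+\om)}e^{-ikx}G\,v\,w_r\,dr .
\end{equation}

A family of vectors $\psi\in\cK_5$, with $\|\psi\|\le1$, is \emph{regular at scale $R\ge1$} if $a(k)\psi=0$ for $\om\ge C$ and
\[\||x|^n\psi\|\le C_nR^n,\qquad\|\partial_\om^na(k)\psi\|\le C_n(R+\om^{-1})^n\om^{-3/2}\qquad(n\ge0).\]
Examples are the vectors $\chi(H)(g\otimes\Xi)\in L^2(\R^3_P;\F)$, with $\chi$ supported below $E(0)+5\e$, where
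\begin{equation}\label{data}
\|\partial_P^ng\|\le C_nR^{n},\qquad\|\partial_\om^nb(k)\Xi\|\le C_n\om^{-3/2-n}.
\end{equation}
Indeed, \eqref{pull} and the Helffer--Sj\"ostrand formula express $b(k)\chi(H(P))$ as $\chi(H(P-k)+\om)b(k)$ plus an integral over $z$ of
\[(H(P-k)+\om-z)^{-1}G(k)v\,(H(P)-z)^{-1},\]
and both terms can be differentiated in $\om$ and $P$.

Let $\cD_j$ be the span of such vectors, with $\chi$ supported below $E(0)+j\e$ and $g\in C_c^\infty$, where $\Xi$ has finitely many photons with smooth wave functions, compactly supported away from $k=0$. Then $\cD_j$ is dense in $\cK_j$. Its elements are multiples of vectors regular at scale $1$, and they satisfy $\|a(k)\psi\|\lesssim\om^{-1/2}$. We put $\cD=\cD_1$.

For $\psi$ regular at scale $R$, $t\ge R^{1.01}/2$ and $t$-cutoffs $\zeta$, Lemma \ref{cone} and \eqref{duh} give
\begin{gather}
\|\1(|x|\ge t/500)\psi_t\|+\|\1(s\le-t/50)\zeta a\psi_t\|=O(t^{-n}),\label{ap1}\\
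\|\om^{1/2}\1(\om\le\sigma)a\psi_t\|\lesssim\sigma^{1/2}(1+\sigma t),\label{ap2}\\
\|\1(\om\le\sigma)a\psi_t\|\lesssim\sigma(1+t)\qquad\text{if }\psi\in\cD .\label{ap3}
\end{gather}
For the second term in \eqref{ap1}, note that both terms of \eqref{duh} are concentrated in $s\ge-t/500$. The other two bounds use $\|\1(\om\le\sigma)G\|\lesssim\sigma$.

\subsection{Asymptotic fields}

We use Cook's argument as in \cite{FGS1}. By Lemma \ref{cone} and \eqref{duh}, the limits $a_+^\sharp(h)$ exist on a dense subset of $\cK_6$ for smooth $h$ compactly supported away from $0$. Since $H_f\le H$, they exist on all of $\cK_6$ whenever $(1+\om^{-1/2})h\in\h$. They satisfy the canonical commutation relations, and $a_+(k)$ lowers the energy and the momentum by $(\om,k)$. If $w\in\cK_5$ is confined at time $t$, the same argument shows that
\begin{equation}\label{cook}
\big\|\1(s\ge-0.9t)\,\zeta\big(a_+w-e^{it(H+\om)}aw_t\big)\big\|=O(t^{-n})
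\end{equation}
for all $t$-cutoffs $\zeta$.

Let $\cV_\sigma\subset\cK_6$ be the common kernel of the $a_+(h)$ with $h$ supported in $\om\ge\sigma$. Applying creation operators to $\cV_\sigma$ identifies $\cK_6$ with the spectral subspace $\{H\otimes1+1\otimes H_f<E(0)+6\e\}$ of $\cV_\sigma\otimes\F_{>\sigma}$. Indeed, this map is isometric by the commutation relations. The complement of its range is invariant under operators $a_+(h)$ that lower the energy by at least $\sigma$. If it were nonzero, it would meet $\cV_\sigma$.

The spaces $\cV_\sigma\otimes\F_{>\sigma}$ increase as $\sigma$ decreases. Let $\widehat\cH\supset\cK_6$ be the completion of their union. The operators $H$ and $P$ extend to $\widehat\cH$, which carries Weyl operators for all $h$ vanishing near $k=0$. Let $\cE_\sigma$ and $P_\sigma$ be the energy and the momentum of the outgoing photons above $\sigma$. They converge as $\sigma\to0$, and we define
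\[\cE=\lim\cE_\sigma,\qquad H_{el}=H-\cE,\qquad P_{el}=P-\lim P_\sigma .\]
These operators commute with each other and with $H$ and $P$. Moreover, $H_{el}$ and $P_{el}$ commute with the Weyl operators. The pair $(H-\cE_\sigma,P-P_\sigma)$ acts as $(H,P)$ on $\cV_\sigma$, so $H_{el}\ge E(P_{el})$. Hence
\begin{equation}\label{EK}
|P-P_{el}|\le\cE,\qquad\text{and}\qquad\cE\le(1+Cp_\e)K\quad\text{on }\cK_6 .
\end{equation}

\subsection{Removing the radiation emitted before time $T$}

Fix smooth functions $J$ and $\zeta_1$ with values in $[0,1]$. Let $J=0$ on $(-\infty,0.1]$ and $J=1$ on $[0.2,\infty)$. Let $\zeta_1=0$ on $(-\infty,1]$ and $\zeta_1=1$ on $[1.1,\infty)$. For $\sigma\ge\sigma_T$, put $\zeta_\sigma=\zeta_1(\om/\sigma)$ and
\[\Theta=\tfrac\pi2\,\zeta_\sigma J(1+s/T)\zeta_\sigma,\qquad j=(j_0,j_\infty)=(\cos\Theta,\sin\Theta).\]
Then $j:\h\to\h\oplus\h$ is an isometry, and $j_0=1$ on $\om\le\sigma$. The operator $j_0-1$ contains the factor $\Theta$, and $j_0$ contains the factor $\Theta-\pi/2$. From this, we see that $\tilde\jmath_0=\om^{1/2}j_0\om^{-1/2}$ is bounded by an absolute constant, and that the operators
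\begin{equation}\label{jloc}
\1(s\le-T)\,\zeta\,(\tilde\jmath_0-1)\qquad\text{and}\qquad\tilde\jmath_0\,\zeta'\,\1(s\ge-0.75T)
\end{equation}
are negligible. Here $\zeta$, $\zeta'$ are $T$-cutoffs, and $\zeta'$ is supported in $\om\ge1.1\sigma$. If $j'$ belongs to $(T',\sigma')$, with $T'\ge2T$ and $1.1\sigma'\le\sigma$, then likewise
\begin{equation}\label{nest}
j_0'j_0-j_0'\quad\text{and}\quad\tilde\jmath_0'\tilde\jmath_0-\tilde\jmath_0'\quad\text{are negligible.}
\end{equation}

Let $\Gc(j):\F\to\F\otimes\F$ be the second quantization of $j$; see \cite{DG}. Applied to the outgoing photons, it defines an isometry
\[W=W_{T,\sigma}:\widehat\cH\to\widehat\cH\otimes\F,\qquad W_T:=W_{T,\sigma_T}.\]
The second factor is auxiliary, and we denote its energy by $H_f'$. All other operators act on the first factor. The map $W$ commutes with $P_{el}$, and
\begin{equation}\label{Wa}
a_+W=Wj_0a_+,\qquad\la\cE\ra_{Ww}=\|\tilde\jmath_0\,\om^{1/2}a_+w\|^2\lesssim\la\cE\ra_w .
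\end{equation}
We compare $W$ with the isometry $\Gc_t=\Gc(e^{-it\om}je^{it\om}):\cH\to\cH\otimes\F$, which acts on the photons at time $t$. It commutes with $x$, and with $a(k)$ for $\om\le\sigma$.

\begin{lemma}\label{split}
Let $w\in\cK_m$, with $m\le4$ and $\|w\|\le1$.

(a) Up to a negligible error, $Ww$ lies in $\cK_{m+1}\otimes\F$. Moreover, $\|\cE Ww\|\lesssim1$.

(b) If $w$ is confined at a time $t\ge0.99T$, then $e^{-it(H+H_f')}Ww-\Gc_tw_t$ is negligible.
\end{lemma}

\begin{proof}
(a) The vector $w$ has at most $6\e/\sigma$ outgoing photons above $\sigma$. The $n$-th derivative of $e^{ir\om}je^{-ir\om}$ in $r$ is $O(T^{-n})$. Hence the $n$-fold iterate of $Y\mapsto(H+H_f')Y-YH$, applied to $W$, is $O((\sigma T)^{-n})$ on $\cK_6$. Now use \eqref{syl}. The case $n=1$ gives the bound on $\cE Ww$.

(b) The free field terms cancel in the derivative of $e^{it(H+H_f')}\Gc_te^{-itH}$. Up to unitary factors and a constant, what remains is
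\[v^2\Gc_t-\Gc_tv^2=\Big(D^2+\sum_l[v_l,D_l]\Big)\Gc_t+2D\cdot\Gc_tv ,\]
where $v\Gc_t-\Gc_tv=D\Gc_t$. Here $D$ is a field operator with test functions supported in $\om\ge\sigma$. Their norms, and those of their $x$-derivatives, are bounded by those of $C\Theta e^{it\om}e^{-ikx}G$. This vector is rapidly decreasing in $t-0.9T-|x|$. By Lemma \ref{cone}, Cook's integral converges on a dense subset of $\cK_6$. The limit is an isometry $W':\cK_6\to\cH\otimes\F$. For $w$ as in (b), the part of the integral from $t$ on is negligible.

It remains to compare $W'$ with $W$. For $w',w''\in\cK_6$, the operator $W'$ satisfies
\begin{align*}
\la a_+^*(h)w''\otimes\Xi,W'w'\ra&=\la w''\otimes\Xi,W'a_+(j_0h)w'\ra,\\
\la w''\otimes a^*(h)\Xi,W'w'\ra&=\la w''\otimes\Xi,W'a_+(j_\infty h)w'\ra ,
\end{align*}
by the corresponding identities at finite $t$. For $\xi\in\cV_\sigma$, \eqref{cook} and a density argument give
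\[\|\Gc_t\xi_t-\xi_t\otimes\Omega_f\|\le\|\Theta e^{it\om}a\xi_t\|\longrightarrow\|\Theta a_+\xi\|=0 .\]
So $W'\xi=\xi\otimes\Omega_f$, and $W'^*(\xi\otimes\Omega_f)=\xi$. The operator $W$ obeys the same three relations, and they determine the projection onto $\cK_6\otimes\F$. By (a), this projection of $Ww$ has almost full norm. Hence $W'w-Ww$ is negligible.
\end{proof}

\section{Proofs of Theorems \ref{main1} and \ref{main2}}\label{proofs}

Both theorems rest on the following proposition, which is proved in Section \ref{key}.

\begin{proposition}\label{decay}
Let $\e$ be sufficiently small.

(a) On $\cK_5$, we have $K\le2\cE$ and $H_{el}=E(P_{el})$.

(b) Let $\psi\in\cH_\Sigma$ be regular at scale $R$, with $\la K\ra_\psi\lesssim R^{-3/2}$. Then, uniformly in $R$,
\[\la\cE\ra_{W_T\psi}\lesssim T^{-1+6\delta}\qquad\text{for }T\ge R^{1.01}.\]
\end{proposition}

Part (b) applies to every $\psi\in\cD$, with $R=1$. By \eqref{jloc} and \eqref{Wa}, it implies
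\begin{equation}\label{late}
\|\1(s\le-T)\,\zeta\,\om^{1/2}a_+\psi\|^2\lesssim T^{-1+6\delta}
\end{equation}
for $T$-cutoffs $\zeta$. We put $u=\nabla E(P)$ and $u_+=\nabla E(P_{el})$. Then $|u-u_+|\lesssim\cE^{1/2}$.

\subsection{Motion on a straight line}

Let $\psi$ be as in Proposition \ref{decay}(b), and let $t_0\ge R^{1.01}$ be large. Define $\phi$ by
\[\phi_{t_0}=\chi(H)\,\1(|x|\le t_0/100)\,e^{-it_0H}\,\1_{\cK_2}W_{t_0}\psi ,\]
where $\1_{\cK_2}$ is the projection onto $\cK_2$, $\chi(H)=1$ on $\cK_2$, and $\chi$ is supported below $E(0)+3\e$. By Lemma \ref{split} and \eqref{ap1}, $\phi-W_{t_0}\psi$ is negligible. Moreover,
\[\la K\ra_\phi\lesssim t_0^{-1+6\delta},\qquad\||x|^n\phi_{t_0}\|\lesssim t_0^n .\]
For $t\ge10t_0$, Lemma \ref{cone} shows that $\phi_t$ is supported in $|x|\le t/200$, up to $O(t^{-n})$.

\begin{lemma}\label{eik}
Let $\tau\ge t_0$, $t=t_0+\tau$, $Z=\tau t_0^{-1/6}$ and $\nu=\om-u\cdot k$. Then
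\begin{equation}\label{traj}
\|(x-tu)\phi_t\|\lesssim t_0+Z .
\end{equation}
For $\om\le1$, and with errors $O(\om^{-1/2}Z(1+\om\tau)^2)$,
\begin{gather}
e^{i\tau(H(P-k)+\om)}b(k)\phi_t\approx b(k)\phi_{t_0}+(e^{i\nu\tau}-1)f_u(k)\phi_{t_0},\label{eik1}\\
b(k)\phi_t\approx e^{-i\tau(H(P-k)+\om)}b(k)\phi_{t_0}+(1-e^{-i\nu\tau})f_u(k)\phi_t .\label{eik2}
\end{gather}
\end{lemma}

\begin{proof}
Let $v(r)=e^{irH}ve^{-irH}$ and $z(r)=\int_0^r(v(r')-u)\phi_{t_0}\,dr'$. We claim that
\[\|(H+1)z(r)\|\lesssim Z\qquad(0\le r\le\tau).\]
Put $\lambda=t_0^{-1/2}$. The part of $\phi$ with $K>\lambda$ has norm $O(t_0^{-1/6})$, so it contributes $O(Z)$ to $z$. The remaining part contributes $O(\tau\lambda^{1/3})$ to $\1(K\le2\lambda)z$, by Lemma \ref{soft}(b). It contributes $O(1/\lambda)$ to $\1(K>2\lambda)z$, by \eqref{syl}, since $i[K,\int_0^rv]=v(r)-v(0)$. The same identity lets us move $H$ onto $\phi$. This proves the claim, and \eqref{traj} follows from $i[H,x]=v$.

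In each fiber, $u$ is a constant vector. Let $U(r)=e^{irH(P-k)}e^{-irH(P)}e^{irk\cdot u}$. Then
\[U'(r)=-iU(r)\big(k\cdot(v(r)-u)-k^2/2\big),\qquad\|U'(r)(H+1)^{-1}\|\lesssim\om .\]
An integration by parts against $z$ gives $\|(U(r)-1)\phi_{t_0}\|\lesssim\om Z(1+\om\tau)$. By \eqref{pull}, the left side of \eqref{eik1} equals
\[b(k)\phi_{t_0}+i\int_0^\tau e^{i\nu r}U(r)G(k)\big(z'(r)+u\phi_{t_0}\big)\,dr .\]
Integrating by parts in the first term, and replacing $U$ by $1$ in the second, we get \eqref{eik1}. Finally, $e^{-i\tau(H(P-k)+\om)}=e^{-i\nu\tau}e^{-i\tau H(P)}U(\tau)^*$, which yields \eqref{eik2}.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

Part 1 was proved in Section \ref{out}.

For part 2, let $\psi\in\cD$ and $t_0=t^{0.9}$. By \eqref{traj}, $(x/t-u_+)\phi_t\to0$. Let $\Gc_t$ belong to $W_{t_0}$. By Lemma \ref{split} and density,
\[e^{-it(H+H_f')}W_{t_0}\psi'-\Gc_t\psi'_t\longrightarrow0\qquad\text{for all }\psi'\in\cH_\Sigma .\]
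We use this for $\psi'=u_+\psi$. For $\psi'=\psi$ the difference is negligible, also after multiplication by $x$. As $\Gc_t$ commutes with $x$, and $W_{t_0}$ with $u_+$, we obtain $e^{itH}(x/t)\psi_t\to u_+\psi$. Hence the resolvents of the components converge strongly on $\cH_\Sigma$, and part 2 follows.

For part 3, let $\psi\in\cD$. Let $\zeta$ be a fixed smooth bump function of $\om/\om_0$, supported in $[\om_0/2,2\om_0]$. It suffices to show that
\begin{equation}\label{dyad}
\|\zeta(a_++f_{u_+})\psi\|^2\lesssim\om_0^{\delta}\qquad(\om_0\to0),
\end{equation}
and to sum over dyadic $\om_0$. Put $t_0=\om_0^{-0.9}$ and $\tau=\om_0^{-1-8\delta}$.

In the region $s\le-\tau/2$, the function $\zeta f_{u_+}$ is negligible. By \eqref{late}, the squared norm of $\zeta a_+\psi$ there is $O(\tau^{-1+6\delta}/\om_0)=O(\om_0^\delta)$.

Consider the region $s>-\tau/2$. Since $\om_0\ll\sigma_{t_0}$, \eqref{Wa} allows us to replace $\psi$ by $\phi$. We may then replace $u_+$ by $u$, with an error $O(\om_0^{0.4})$. By \eqref{cook}, we may also replace $a_+\phi$ by $e^{it(H+\om)}a\phi_t$, where $t=t_0+\tau$. This is $e^{it_0(H+\om)}e^{-ikx}$ applied to the left side of \eqref{eik1}.

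After multiplication by $\zeta$, the error in \eqref{eik1} has norm $O((\om_0\tau)^3t_0^{-1/6})$. By \eqref{ap3} and Lemma \ref{split}, the term $b\phi_{t_0}$ has norm $O(\om_0t_0)$. Dropping the factor $e^{it_0\om}e^{-ikx}$ costs $O(\om_0t_0+\om_0^{3/2}\tau)$, by the bound on $x\phi_{t_0}$ and the H\"older continuity of $u$. All these errors are $O(\om_0^{0.1})$. Therefore, in this region,
\[\zeta(a_++f_u)\phi=\zeta e^{i\nu\tau}f_u\phi+O(\om_0^{0.1}).\]
The first term on the right is concentrated at $s=-(1-u\cdot\hat k)\tau$, so it is negligible for $s>-\tau/2$. This proves \eqref{dyad}. \qed

\subsection{Proof of Theorem \ref{main2}}

\subsubsection*{Step 1: The photon representation}
Let $\cH'\subset\widehat\cH$ be the closed subspace generated from $\cH_\Sigma$ by the Weyl operators. On $\cH'$, we have $P_{el}\in\cB$ and $H_{el}=E(P_{el})$. The operators $a_+(k)+f_{u_+}(k)$ satisfy the canonical commutation relations. By \eqref{number}, their number operator is finite on $\cD$, which generates $\cH'$. So they form a multiple of the Fock representation \cite[Theorem 5.2.14]{BR}. Thus
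\[\cH'\cong\mathcal M\otimes\F,\qquad a_+(k)=a(k)-f_{u_+}(k),\]
and $P_{el}$ acts on $\mathcal M$. The operators $H$ and $P$ now have the form of $H^{as}$ and $P^{as}$, with $p=P_{el}$. Also, $\cH_\Sigma$ is the spectral subspace $\{H<\Sigma\}$ of $\cH'$. It remains to prove that $P_{el}$ has simple Lebesgue spectrum on $\mathcal M$, filling $\cB$.

\subsubsection*{Step 2: A second splitting}
Let $\psi$ be as in Proposition \ref{decay}(b), $t_0=t^{0.9}\ge R^{1.01}$, and $\sigma_t\le\sigma\le t^{-0.99}$. Let $\Gc_t$ now belong to $W=W_{t,\sigma}$, and put $\Phi=\Gc_t\phi_t$. By Lemma \ref{split}, $\Phi$ coincides with
\[V_t\psi:=e^{-itH}\1_{\cK_4}W_{t,\sigma}W_{t_0}\psi ,\]
up to a negligible error and a unitary operator on the auxiliary factors. For bounded H\"older continuous $F$, we claim that
\begin{equation}\label{transfer}
\|F(P)\Phi-\Gc_tF(P)\phi_t\|\lesssim\|F\|_{C^{1/2}}\,t^{-1/4}.
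\end{equation}
Indeed, mollify $F$ so that its Fourier transform is supported in $|y|\le t^{1/2}$. This costs $\|F\|_{C^{1/2}}t^{-1/4}$, and then $F(P)\phi$ is confined at time $t$. So Lemma \ref{split} lets us replace $\Gc_t$ by $W$. On both $\phi$ and $W\phi$, we may replace $F(P)$ by $F(P_{el})$, by \eqref{EK} and \eqref{Wa}, since $\la\cE\ra_\phi^{1/2}\lesssim t^{-0.4}$. Finally, $F(P_{el})$ commutes with $W$.

\subsubsection*{Step 3: Lebesgue spectrum}
Take $\sigma=\sigma_t$. Let $\mu_\psi$ be the spectral measure of $P_{el}$ in $\psi$, and let $n_t(P)=\|\Phi(P)\|^2$. By \eqref{traj} and \eqref{transfer}, $\|(x-tu)\Phi\|\lesssim t^{0.9}$. Since $\nabla n_t=2\operatorname{Re}\la\Phi,(\nabla_P+itu)\Phi\ra$, it follows that
\[\|\nabla n_t\|_{L^1}\lesssim t^{0.9}.\]
Let $\|\cdot\|_*$ be the norm dual to the bounded Lipschitz functions. By \eqref{EK}, \eqref{nest} and Proposition \ref{decay},
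\[\|n_t-\mu_\psi\|_*\lesssim\la\cE\ra_{W_tW_{t_0}\psi}+O(t^{-n})\lesssim t^{-1+6\delta}.\]
Mollification gives $\|n\|_{L^1}\lesssim\ell\|\nabla n\|_{L^1}+\ell^{-1}\|n\|_*$ for $\ell\le1$. Hence $\|n_t-n_{2t}\|_{L^1}\lesssim t^{-0.04}$. Summing over dyadic times, we find that $\mu_\psi$ is absolutely continuous, and that
\begin{equation}\label{TV}
\|n_t-\mu_\psi\|_{L^1}\lesssim t^{-0.04}.
\end{equation}
Since $\cD$ generates $\cH'$, $P_{el}$ has absolutely continuous spectrum on $\mathcal M$.

To see that the spectrum fills $\cB$, fix $p\in\cB$, and let $R\to\infty$ and $\rho=R^{-3/2}$. Let $\Xi$ be the normalized multiple of $\Gamma(\zeta_\rho)\Psi^\rho(p)\otimes\Omega_f$. We apply Lemma \ref{compare} to the pair of scales $(\rho,2\rho)$. It gives $\la\tK\ra\lesssim\eta\rho$ in $\Psi^\rho(p)$. So this vector has no photons in $(\rho,2\rho]$, with probability close to $1$, and the normalizing factor is bounded. Since $\Gamma(\zeta_\rho)$ commutes with $\tK$, \eqref{cmp1} for the pair $(0,2\rho)$ gives $\la K(p)\ra_\Xi\lesssim\rho$.

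By \eqref{pull}, $b(k)\Psi^\rho=L(k)^{-1}G(k)v^\rho\Psi^\rho$ for $\om>\rho$, where $L(k)=H^\rho(p-k)+\om-E^\rho(p)\ge\om/2$. Differentiating in $\om$, we see that $\Xi$ satisfies \eqref{data}. By Lemma \ref{soft}(b), $\la K(P)\ra_\Xi\lesssim R^{-3/2}$ for $|P-p|\le1/R$.

Let $g(P)=R^{3/2}g_0(R(P-p))$, where $g_0$ is smooth, normalized and supported in the unit ball. Let $\psi=\chi(H)(g\otimes\Xi)$, where $0\le\chi\le1$, $\chi=1$ near $E(p)$, and $\chi$ is supported below $\Sigma$. This family satisfies the hypotheses of Proposition \ref{decay}(b). By \eqref{EK}, $\|\mu_\psi-|g|^2\|_*\lesssim R^{-3/2}$.

For $t=R^{1.13}$, we thus have $\|n_t-|g|^2\|_*\lesssim t^{-1+6\delta}$ and $\|\nabla|g|^2\|_{L^1}\lesssim t^{0.9}$. The mollification inequality and \eqref{TV} give $\|\mu_\psi-|g|^2\|_{L^1}\to0$. If $P_{el}$ had no spectral weight on a subset of $\cB$ of positive measure, this would fail at a density point $p$ of that set.

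\subsubsection*{Step 4: Multiplicity one}
Let $\psi\in\cD$ and $\sigma=\rho=t^{-1+7\delta}$. We show that $\Phi(P)$ is close to a multiple of a fixed vector of $\F=\F_{>\rho}\otimes\F_{\le\rho}$, in the first tensor factor.

Consider first the modes $\om\le\rho$. Let $\tau=t-t_0$ and
\[c_t(k,P)=\1(t^{-2}\le\om\le\rho)\,(1-e^{-i\nu\tau})f_u(k).\]
Its H\"older norm in $P$ is $O(\om^{-1/2}t)$. The map $\Gc_t$ commutes with $b(k)$ for $\om\le\rho$. So \eqref{eik2}, \eqref{ap3} and \eqref{transfer} give
\[\|\1(t^{-2}\le\om\le\rho)(b-c_t)\Phi\|\lesssim\rho t_0+(\rho t)^3t_0^{-1/6}+\rho t\cdot t^{-1/4}\longrightarrow0 .\]
By \eqref{ap3} and Lemma \ref{split}, the probability that $\Phi$ contains a photon below $t^{-2}$ tends to $0$. Thus the modes $\om\le\rho$ are asymptotically in the coherent state with amplitude $c_t(\cdot,P)$.

Next, we bound the energy. Decompose $y=\om^{1/2}a_+\psi$ as
\[y=(1-\zeta_{2\rho}^2)y+\zeta_{2\rho}\1(s\le-t/2)\zeta_{2\rho}y+\zeta_{2\rho}\1(s>-t/2)\zeta_{2\rho}y .\]
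By \eqref{number}, the squared norm of the first term is at most $Cp_\e^2\rho\|\psi\|^2+o(\rho)$. By \eqref{late}, that of the second is $o(\rho)$. By \eqref{jloc}, $\tilde\jmath_0$ is negligible on the third. Hence \eqref{nest}, \eqref{Wa} and Proposition \ref{decay}(a) give
\[\la K\ra_{V_t\psi}\le Cp_\e^2\rho\|\psi\|^2+o(\rho).\]
By \eqref{proj}, the modes $\om>\rho$ are then in the state $\Psi^\rho(P)$, up to a squared norm $Cp_\e\|\psi\|^2+o(1)$.

Let $\Pi_t(P)$ be the rank-one projection onto the tensor product of $\Psi^\rho(P)$ and the coherent state. It does not depend on $\psi$. For small $\e$, we have shown that
\begin{equation}\label{rank1}
\limsup_{t\to\infty}\|(1-\Pi_t)V_t\psi\|\le\tfrac1{10}\|\psi\| .
\end{equation}
By density, this holds for all $\psi\in\cH_\Sigma$. Also, $\|V_t\psi\|\to\|\psi\|$.

Suppose that the multiplicity of $P_{el}$ exceeds one on a set of positive measure. Then there is a partial isometry $Y\ne0$ on $\mathcal M$ that commutes with $P_{el}$ and satisfies $Y^2=0$. On $\cH'$, it commutes with $H$, $P$ and the maps $W$, and so does $Y^*$. Since $\cH_\Sigma$ generates $\cH'$, there is a unit vector $\psi\in\cH_\Sigma$ with $Y^*Y\psi=\psi$.

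Extend $Y$ from $\cH'\cap\cK_6$ to $\cH$ by zero. It is decomposable with respect to $P$, so $\Pi_tY\Pi_t=\gamma_t(P)\Pi_t$ with a function $|\gamma_t|\le1$. Applying \eqref{rank1} to $\psi$ and to $Y\psi$, we get
\[\limsup_{t\to\infty}\|YV_t\psi-\gamma_t(P)V_t\psi\|\le\tfrac3{10}.\]
But the two vectors are orthogonal, since they lie in the ranges of $Y$ and of $Y^*Y$. The norm of the first tends to $1$. This is a contradiction.

Hence $\mathcal M\cong L^2(\cB,dp)$, with $P_{el}=p$, and the resulting identification is $\Omega_+$. \qed

\section{Proof of Proposition \ref{decay}}\label{key}

\subsection{Localization in the excess energy}

We call a bounded family $w\in\cK_5$ \emph{$T$-localized} if it is confined at the times $T$ and $2T$, if $\1(s\le-T/10)\zeta aw_T$ is negligible for all $T$-cutoffs $\zeta$, and if
\begin{equation}\label{softE}
\|\om^{1/2}\1(\om\le\sigma_T)aw_t\|^2\lesssim T^{-1+3\delta}\qquad(T\le t\le2T).
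\end{equation}
The second condition says that there are no incoming photons.

Let $E_\lambda$ be $E$ mollified at the scale $\lambda$. Let $\vartheta\in C_c^\infty(-2,2)$ take values in $[0,1]$ and equal $1$ on $[-1,1]$. We define
\[S_\lambda=\vartheta\big((H-E_\lambda(P))/\lambda\big),\]
multiplied by a smooth cutoff in $P$ that equals $1$ on $\cK_6$. On $\cK_6$, we have $|E_\lambda-E|\le\lambda/10$. So $S_\lambda=1$ for $K\le\lambda/2$, and $S_\lambda=0$ for $K\ge3\lambda$.

\begin{lemma}\label{loc}
Let $\psi$ be regular at scale $R$, $T\ge R^{1.01}$ and $\sigma_T\le\lambda\le20\e$. Then $S_\lambda\psi$ is $T$-localized. If $\psi\in\cH_\Sigma$, so is $S_\lambda\1_{\cK_2}W_T\psi$.
\end{lemma}

\begin{proof}
For $0.99T\le t\le2.01T$, the vector $\psi_t$ satisfies \eqref{ap1}, and \eqref{ap2} with $\sigma=\sigma_T$. The same holds for $\Gc_t\psi_t$. Indeed, $\Gc_t$ commutes with $x$, and it changes neither the modes $\om\le\sigma_T$ nor, up to a negligible error, those in $s\le-t/50$. By Lemma \ref{split}, these bounds pass to $e^{-itH}\1_{\cK_2}W_T\psi$.

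The derivatives of order $n$ of $S_\lambda$, as a function of $(H,P)$, are $O(\lambda^{-n})$. So, up to a negligible error, $S_\lambda$ is a superposition of space-time translations of length at most $T^{1-\delta/2}$, with polynomially bounded total weight. This proves the first two conditions. For \eqref{softE}, use the Fourier transform in $H$ alone. The weight is then bounded, and functions of $P$ commute with the soft photon energy.
\end{proof}

\subsection{The virial estimate}

\begin{lemma}\label{virial}
Let $\theta>0$, and let $\e$ be small, depending on $\theta$. Let $\sigma_T\le\lambda\le60\e$, and let $w\in\operatorname{Ran}\1(K\le\lambda)$ be $T$-localized. Then
\begin{align}
\la K-\cE\ra_w&\le\theta\lambda\|w\|^2+CT^{-1+3\delta},\label{vir1}\\
\la\cE\ra_{W_{2T}w}&\lesssim\theta\lambda\|w\|^2+T^{-1+3\delta}.\label{vir2}
\end{align}
\end{lemma}

\begin{proof}
Let $M$ be large, $\rho=M\lambda$ and $\mu=\e+\rho$. Let $\zeta_*$ be a $T$-cutoff with values in $[0,1]$, supported in $[0.6\sigma_T,2\rho]$ and equal to $1$ on $[\sigma_T,\rho]$. Put $\zeta=\om^{1/2}\zeta_*$. We work in the fibers, and set
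\[y_t=\zeta\,b\,w_{T+t}\qquad(0\le t\le T).\]
Lemma \ref{soft}(a), at the scales $\rho$ and $2\rho$, gives $\|y_t\|^2\lesssim\rho\|w\|^2$. Together with \eqref{softE}, it also gives
\begin{equation}\label{v1}
\big|\|y_t\|^2-\la K\ra_w\big|\lesssim(M^{-1/2}+\eta^{1/2}+M\eta)\lambda\|w\|^2+T^{-1+3\delta}.
\end{equation}
By \eqref{pull},
\[\la y_t,(H(P-k)-E(0)+\om)y_t\ra=\la y_t,\zeta b\bH w_{T+t}\ra+\la y_t,\zeta Gvw_{T+t}\ra\lesssim(\e\rho+\rho^2)\|w\|^2 .\]
Here we used that $\bH w$ also has spectral support in $K\le\lambda$, and that $\|\zeta G\|\lesssim\rho^{3/2}$. By \eqref{vel}, $\bH\le2(H(P-k)-E(0))+4k^2$. Hence
\begin{equation}\label{v2}
\|(\bH+\mu)^{1/2}y_t\|^2\lesssim\mu\rho\|w\|^2 .
\end{equation}

Let $m$ be smooth, with values in $[0,1]$, equal to $0$ on $(-\infty,-0.4]$ and to $1$ on $[-0.2,\infty)$. We define
\[m_t(s)=m\Big(\frac{s-t}T\Big)-m\Big(\frac{-t}T\Big),\qquad N(t)=\la y_t,m_t(s)y_t\ra+m\Big(\frac{-t}T\Big)\la K\ra_w .\]
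By \eqref{pull},
\[i\partial_ty_t=(H(P)+\om-k\cdot v+k^2/2)\,y_t-\zeta Gvw_{T+t}.\]
Note that $i[\om,m_t]=m'/T$, where $m'$ stands for $m'((s-t)/T)$. Therefore
\begin{align*}
TN'(t)={}&m'(-t/T)\big(\|y_t\|^2-\la K\ra_w\big)+\big\la y_t,\big(\tfrac12(\om m'+m'\om)-\hat k\cdot v\,m'\big)y_t\big\ra\\
&-2\operatorname{Im}\la y_t,Tm_t\zeta G\,vw_{T+t}\ra .
\end{align*}
The first term is controlled by \eqref{v1}. By \eqref{vel} and \eqref{v2}, the second is $O(\mu^{1/2}\rho\|w\|^2)$. Since $|Tm_t(s)|\lesssim|s|$, we have
\[\|Tm_t\zeta G\|\lesssim\|s\zeta G\|\lesssim\rho^{1/2}.\]
So the polarized form of \eqref{vel}, with \eqref{v2}, bounds the third term by $O(\mu^{1/2}\rho\|w\|^2)$ as well. Choosing first $M$ large and then $\e$ small, we obtain
\[N(T)\ge N(0)-\theta\lambda\|w\|^2-CT^{-1+3\delta}.\]

The variables $s$ for $b=e^{ikx}a$ and for $a$ differ by $\hat k\cdot x$. This is at most $T/50$ at the times $T$ and $2T$, up to negligible errors. Since there are no incoming photons, $N(0)-\la K\ra_w$ is negligible. On the other hand, $N(T)\le\|\1(s\ge0.6T)y_T\|^2$. Up to a negligible error, this is at most $\|\1(s\ge0.5T)\zeta aw_{2T}\|^2$.

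Let $y=\om^{1/2}a_+w$ and $\Lambda=\1(s\ge-1.5T)\zeta_*$. By \eqref{cook} at time $2T$, we conclude that
\[\|\Lambda y\|^2\ge\la K\ra_w-\theta\lambda\|w\|^2-CT^{-1+3\delta}.\]
Since $\|\Lambda\|\le1$ and $\|y\|^2=\la\cE\ra_w$, this proves \eqref{vir1}. By \eqref{EK}, it also gives
\[\|y-\Lambda^*\Lambda y\|^2\le\|y\|^2-\|\Lambda y\|^2\le2\theta\lambda\|w\|^2+CT^{-1+3\delta}.\]
For the splitting $W_{2T}$, the operator $\tilde\jmath_0\Lambda^*$ is negligible by \eqref{jloc}, because $1.1\sigma_{2T}<0.6\sigma_T$. Now \eqref{vir2} follows from \eqref{Wa}.
\end{proof}

\subsection{Proof of part (a)}

Apply \eqref{vir1} to $w=S_\lambda\psi$, with $\psi\in\cD_5$ and $\lambda\le20\e$, and let $T\to\infty$. By density, $K-\cE\le3\theta\lambda$ on the spectral subspace $\{K\le\lambda/2\}$ of $\cK_5$. Since $K$ and $\cE$ commute and $\lambda$ is arbitrary, $K\le2\cE$ for small $\theta$.

We apply this inequality to the first factor of $\cV_\sigma\otimes\F_{>\sigma}$. On $\cK_5$, it gives
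\[0\le H-\cE_\sigma-E(P-P_\sigma)\le2(\cE-\cE_\sigma).\]
The limit $\sigma\to0$ yields $H_{el}=E(P_{el})$.

\subsection{Proof of part (b)}

Lemma \ref{virial} treats one energy scale at a time. To combine the scales, we use the seminorm
\[X(w)=\sum_{\lambda=1,\frac12,\frac14,\dots}\lambda^{\gamma/2}\,\|\1(\cE>\lambda)w\|,\qquad\gamma=1-\delta .\]
By Chebyshev's inequality,
\begin{equation}\label{interp}
X(w)\le C_\delta\,\|w\|^{1-\gamma}\la\cE\ra_w^{\gamma/2}.
\end{equation}

First, $X(W_{2T}\psi)$ and $X(W_{2T}W_T\psi)$ differ negligibly. Indeed, $X$ depends only on the reduced state on $\widehat\cH$. The two maps are second quantizations of one-photon isometries, whose first components differ negligibly by \eqref{nest}. By polar decomposition, the remaining components then differ negligibly as well, up to an isometry of the auxiliary space. At most $6\e/\sigma_{2T}$ photons are affected, so the reduced states differ negligibly in trace norm.

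Let $w=\1_{\cK_2}W_T\psi$, and let $\lambda_0\in[\sigma_T,2\sigma_T)$ be a power of $2$. We decompose
\[w=S_{\lambda_0}w+\sum_{\lambda_0<\lambda\le20\e}w^\lambda,\qquad w^\lambda=(S_\lambda-S_{\lambda/2})w ,\]
where $\lambda$ runs over powers of $2$. By \eqref{EK} and \eqref{Wa}, $\cE$ has expectation $O(\sigma_T)$ in $W_{2T}S_{\lambda_0}w$. The vector $w^\lambda$ has spectral support in $\lambda/4\le K\le3\lambda$. So, by part (a),
\[\|w^\lambda\|\le\|\1(\cE>\lambda/16)w\| .\]
It is $T$-localized by Lemma \ref{loc}. Hence \eqref{vir2} and \eqref{interp} give
\[X(W_{2T}w^\lambda)\lesssim(\theta\lambda)^{\gamma/2}\|w^\lambda\|+T^{-1/2+2\delta}.\]
There are $O(\log T)$ terms. Summing them, and choosing $\theta$ small, we arrive at
\[X(W_{2T}\psi)\le\tfrac12X(W_T\psi)+CT^{-1/2+3\delta}.\]

For $R^{1.01}\le T\le2R^{1.01}$, we have $X(W_T\psi)\lesssim\la K\ra_\psi^{\gamma/2}\lesssim T^{-1/2}$, by \eqref{EK}, \eqref{Wa} and \eqref{interp}. Since $\frac12<2^{-1/2+3\delta}$, induction gives
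\[X(W_T\psi)\lesssim T^{-1/2+3\delta}\qquad\text{for all }T\ge R^{1.01}.\]
Finally, $\|\cE^{1/2}\1(\cE\le1)W_T\psi\|\lesssim X(W_T\psi)$, and the part with $\cE>1$ is negligible by Lemma \ref{split}(a). This completes the proof of Proposition \ref{decay}. \qed

\end{document}
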